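# Convergence of generalized Kähler–Ricci flow and pluriclosed flow on Fano manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a Fano manifold admitting a Kähler–Ricci soliton. We prove that the normalized pluriclosed flow from any pluriclosed metric in $2\pi c_1(M)$ converges smoothly and exponentially to the soliton, modulo automorphisms. No symmetry is assumed. This proves the Kähler–Einstein and soliton convergence conjectures of Apostolov–Streets–Ustinovskiy for generalized Kähler–Ricci flow. On every Fano manifold we also prove a Perelman-type scalar curvature bound, decay of the torsion potential, and a sharp asymptotic lower bound for the entropy.

## 1. Introduction

Let $(M,J)$ be a Fano manifold of dimension $n$. Let $\mathcal S$ be the convex set of closed real 2-forms $F\in2\pi c_1(M)$ with $\omega=F^{1,1}>0$. Since $H^{2,0}(M)=0$, the map $F\mapsto\omega$ identifies $\mathcal S$ with the set of all pluriclosed metrics in the Aeppli class $2\pi c_1(M)$. We study the flow
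$$\partial_tF=F-\rho_B(\omega),\qquad F_0\in\mathcal S,\tag{1.1}$$
where $\rho_B$ is the Bismut–Ricci form. Its $(1,1)$-part is the normalized pluriclosed flow of Streets–Tian [ST]. If $I=-F^{-1}J^*F$ is integrable, then $F$ is a generalized Kähler structure of symplectic type. In that case (1.1) is the normalized generalized Kähler–Ricci flow of [ASU, §2], with time rescaled by a factor of 2.

### Previous results

* Apostolov–Streets–Ustinovskiy [ASU] proved global existence for torus-invariant generalized Kähler data on toric $M$. Their Conjecture 2.12 concerns generalized Kähler data on any Fano manifold. It predicts global existence, convergence to a Kähler–Einstein metric if one exists, and convergence modulo automorphisms to a soliton if one exists and the data are invariant under the torus of the soliton field.
* Huang–Zhu [HZ] proved convergence for torus-invariant generalized Kähler data on toric $M$, with an exponential rate in the Kähler–Einstein case.
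* Streets [S3] determined the maximal existence time of pluriclosed flow on Kähler manifolds, which gives global existence for (1.1). He proved convergence when $c_1<0$ or $c_1=0$.
* For Kähler initial data, the scalar curvature bound is due to Perelman (see [SeT]). Convergence is due to Perelman, Tian–Zhu [TZ2], Tian–Zhang–Zhang–Zhu [TZZZ] and, without invariance, Dervan–Székelyhidi [DS]. See also [GPS].

### New results

A Kähler–Ricci soliton is a Kähler form with $\mathrm{Ric}(\omega_*)+\mathrm i\partial\bar\partial f_*=\omega_*$, where $X=\frac12\operatorname{grad}f_*$ is real holomorphic.

**Theorem A.** *Suppose $M$ admits a Kähler–Ricci soliton $(\omega_*,X)$. For every $F_0\in\mathcal S$ there is $a\in\mathrm{Aut}_0(M)$ such that*
$$\big(a\circ\exp(-tX)\big)^*F_t\longrightarrow\omega_*$$
*exponentially fast in every $C^k$. In particular, if $M$ admits a Kähler–Einstein metric, then $F_t$ itself converges exponentially to a Kähler–Einstein form.*

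For generalized Kähler data, the pulled-back complex structures $I_t$ therefore converge to $J$. Theorem A proves both convergence predictions above and removes the invariance hypothesis from the second. Toric Fano manifolds always admit solitons [WZ], so on them the flow converges from all initial data, invariant or not.

The next theorem needs no soliton. Let $T$ be the Chern torsion, $H$ the Bismut torsion, $\theta$ the Lee form, and $\Box=\partial_t-g^{j\bar k}\partial_j\partial_{\bar k}$. For a real function $f$, put
$$R_f=\tfrac12\big(\mathrm{Scal}-\tfrac1{12}|H|^2+2\Delta_gf-|df|^2\big).$$
With $V_0=\int_M(2\pi c_1)^n$ and $dV=\omega^n/V_0$, Perelman's entropy is
$$\mathcal W(F,f)=\int(R_f+f-n)e^{-f}dV,\qquad\mu(F)=\inf\Big\{\mathcal W(F,f):\int e^{-f}dV=1\Big\}.$$
For a Kähler form $\hat\omega\in2\pi c_1$, let $\Omega$ be the probability volume form with $-\mathrm i\partial\bar\partial\log\Omega=\hat\omega$. Set $\mathcal H(\hat\omega)=\int\log(V_0\Omega/\hat\omega^n)\,\Omega$.

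**Theorem B.** *Let $M$ be any Fano manifold and $F_0\in\mathcal S$. Let $\psi$ solve $\Box\psi=\frac12|T|^2$ with $\psi(0)=0$. Then, for all $t,t'\ge0$:*

1. $|\psi|+|R_\psi|+|d\psi-\theta|\le C$ *and* $|\log(\omega_{t'}^n/\omega_t^n)|\le C(1+|t'-t|)$.
2. $\sup_M|F_t^{2,0}|_{g_t}^2\le C(1+t)^{-3/5}$.
3. *For every Kähler form $\hat\omega\in2\pi c_1$ and $t\ge1$,* $\ \mu(F_t)\ge-\mathcal H(\hat\omega)-C_{\hat\omega}\,t^{-3/5}$.

*The constants are uniform as $F_0$ ranges over a compact segment in $\mathcal S$.*

Part 3 is sharp, because $\mathcal W(\omega_*,f_*)=-\mathcal H(\omega_*)$ for a soliton with $f_*$ normalized.

### Method

There is no scalar Ricci potential. We replace it by a $(1,0)$-form $\zeta$, defined up to gauge, and show that $\zeta$ controls $R_\psi$ (§3). This also gives a short proof of global existence. Repeated gauge fixing then bounds $\zeta$ uniformly in time (§5).

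The entropy bound comes from a comparison with geodesics in the space of Kähler metrics (§6). Finally we apply a continuity method in the initial data, an idea from [TZ2, TZZZ] also used in [AFSU].

Throughout, $C$ and $c$ are positive constants independent of time and uniform over compact segments of initial data.

## 2. Evolution identities

### Notation

Write $\omega=\mathrm ig_{j\bar k}dz^j\wedge d\bar z^k$ and $F^{2,0}=-\mathrm ib$. Let $\nabla$ and $\bar\nabla$ be the $(1,0)$ and $(0,1)$ parts of the Chern connection, and let $\Delta=g^{k\bar l}\nabla_k\nabla_{\bar l}$. Repeated lower indices are summed in a unitary frame. We write $(\cdot,\cdot)$ for the Hermitian product, summed over all indices, and $\langle\cdot,\cdot\rangle$ for its real part.

Since $dF=0$, we have $\partial b=0$ and
$$T_{jk\bar p}=\partial_jg_{k\bar p}-\partial_kg_{j\bar p}=\partial_{\bar p}b_{jk}.$$
Put $\tau_j=T_{jk\bar k}$, so that $\theta=\tau+\bar\tau$. For a $(1,0)$-form $\eta$, define
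$$(\bar\nabla\eta)_{p\bar k}=\partial_{\bar k}\eta_p,\qquad\delta\eta=\operatorname{tr}\bar\nabla\eta,\qquad(N\eta)_{p\bar k}=\overline{T_{jk\bar p}}\,\eta_j,\qquad B\eta=\bar\nabla\eta+N\eta,$$
$$(L\eta)_j=g^{k\bar l}\partial_{\bar l}(\partial\eta)_{kj}+\partial_j\delta\eta,\qquad D\eta=2\,d\operatorname{Im}\eta.$$
The pointwise adjoint of $N$ is $(N^*A)_j=T_{jk\bar p}A_{p\bar k}$, so $N^*g=\tau$. The $(1,1)$-part of $D\eta$ has matrix $\bar\nabla\eta+(\bar\nabla\eta)^*$, and its $(2,0)$-part is $-\mathrm i\partial\eta$. Also $L\partial h=\partial\Delta h$ and
$$(\partial\eta)_{kj}=\nabla_k\eta_j-\nabla_j\eta_k+T_{kj\bar p}\eta_p.\tag{2.1}$$

### Standard facts

See [ST], [S1] and [ASU] for the following. One has $\rho_B=-\mathrm i\partial\bar\partial\log\det g+D\tau$, and hence
$$G:=\dot g-g=\bar\nabla\partial\log\det g-\bar\nabla\tau-(\bar\nabla\tau)^*=-S+Q.\tag{2.2}$$
Here $S$ is the second Chern–Ricci tensor and $Q_{j\bar l}=T_{jk\bar p}\overline{T_{lk\bar p}}$. Moreover,
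$$\delta\tau=-\tfrac12|T|^2,\qquad\dot b=b-\partial\tau=b+\Delta b,\qquad\Box|b|^2\le-|T|^2.\tag{2.3}$$
Thus $\beta(t):=\sup_M|b_t|^2$ is nonincreasing. Expanding $F^n$ by type gives $\omega^n\le F^n\le C\omega^n$, so $c\le\int dV\le1$.

For real $f$, set
$$\gamma_f=\partial f-\tau,\qquad Z_f=\bar\nabla\partial(\log\det g-2f),\qquad s_f=-\operatorname{tr}Z_f.$$
Then $R_f=s_f-|\gamma_f|^2$ (see [S3, §2]), and this is the only expression for $R_f$ that we use. Introduce the pairs of tensors
$$\mathbf a_f=(\nabla\gamma_f,\ B\gamma_f-G),\qquad\mathbf g=(0,g),\qquad\mathbf e_f=\mathbf a_f-\mathbf g.$$
For a Kähler metric, $\mathbf e_f=0$ is the soliton equation. The function $\delta\gamma_f=\Delta f+\frac12|T|^2$ is real, and (2.2) gives
$$G=Z_f+\bar\nabla\gamma_f+(\bar\nabla\gamma_f)^*,\qquad\operatorname{tr}G=2\delta\gamma_f-s_f,\qquad\langle\mathbf a_f,\mathbf g\rangle=s_f-\delta\gamma_f+\langle\gamma_f,\tau\rangle.\tag{2.4}$$
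Integration by parts reads
$$\int\delta\eta\,e^{-f}dV=\int(\eta,\gamma_f)e^{-f}dV,\qquad\int\Delta h\,e^{-f}dV=\int h\,(|\gamma_f|^2-\delta\gamma_f)e^{-f}dV.\tag{2.5}$$

The Bochner formula in the next lemma appears in [S3, §2]. Identity (2.9) is Streets' scalar curvature monotonicity [S2]. We derive both because we need the intermediate formulas.

**Lemma 2.1.** *For a family of $(1,0)$-forms $\eta$, put $E(\eta)=|\nabla\eta|^2+|B\eta|^2$. Then*
$$\Box|\eta|^2=2\langle\dot\eta-L\eta,\eta\rangle-|\eta|^2-E(\eta),\tag{2.6}$$
$$\big|\partial|\eta|^2\big|^2\le2|\eta|^2\big(E(\eta)+|T||\eta||\partial\eta|\big).\tag{2.7}$$

*Proof.* We have $(L\eta)_j=g^{k\bar l}\partial_k\partial_{\bar l}\eta_j+(\partial_jg^{k\bar l})\partial_{\bar l}\eta_k$, so $L=\Delta-N^*\bar\nabla$. Commuting derivatives gives
$$\Delta|\eta|^2=2\langle\Delta\eta,\eta\rangle+|\nabla\eta|^2+|\bar\nabla\eta|^2+S_{j\bar p}\eta_p\bar\eta_j.$$
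By (2.2),
$$\partial_t|\eta|^2=2\langle\dot\eta,\eta\rangle-|\eta|^2+S_{j\bar p}\eta_p\bar\eta_j-|N\eta|^2.$$
Subtracting gives (2.6).

Put $A_{kj}=\nabla_k\eta_j+T_{kj\bar p}\eta_p=\nabla_j\eta_k+(\partial\eta)_{kj}$. Then
$$\partial_k|\eta|^2=A_{kj}\bar\eta_j+\eta_p\overline{(B\eta)_{p\bar k}}.$$
By (2.1), $|A|^2=|\nabla\eta|^2+\operatorname{Re}\big(T_{kj\bar p}\eta_p\overline{(\partial\eta)_{kj}}\big)$. Cauchy–Schwarz now gives (2.7). ∎

**Lemma 2.2.** *Let $\psi$ be any solution of $\Box\psi=\frac12|T|^2$, and drop the subscript $\psi$. Then*
$$\partial_t(\log\det g-2\psi)=n-s,\qquad\Box s=\langle G,Z\rangle-s,\qquad\dot\gamma=L\gamma+N^*G,\tag{2.8}$$
$$\Box R=|\mathbf a|^2-R.\tag{2.9}$$

*Proof.* The equation for $\psi$ says $\dot\psi=\delta\gamma$, so the first identity follows from (2.4). Hence $\dot Z=-\bar\nabla\partial s$, which gives the second.

Since $\partial\gamma=-\partial\tau$, we have $\dot b=b+\partial\gamma$. Differentiating $\tau_j=g^{k\bar l}\partial_{\bar l}b_{jk}$ gives
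$$\dot\tau_j=-(N^*\dot g)_j+\tau_j-g^{k\bar l}\partial_{\bar l}(\partial\gamma)_{kj}.$$
This yields the third identity.

Finally, $\langle G,Z\rangle=|G|^2-2\langle G,\bar\nabla\gamma\rangle$ by (2.4), while (2.6) gives $\Box|\gamma|^2=2\langle G,N\gamma\rangle-|\gamma|^2-E(\gamma)$. Subtracting gives (2.9). ∎

From now on $\psi(0)=0$, and $\gamma,Z,s,R,\mathbf a$ refer to this $\psi$. By (2.3), (2.9) and the maximum principle,
$$0\le\psi\le\tfrac12\beta(0),\qquad R\ge-C,\qquad|\gamma|^2\le s+C.\tag{2.10}$$
For large $C$, the bounded nonnegative function $\Pi=\psi^2+C|b|^2$ satisfies
$$\Box\Pi\le-|\partial\psi|^2-|T|^2.\tag{2.11}$$

Given $\hat\omega$ and $\Omega$ as in §1, put $u=\log(dV/\Omega)$. Then
$$\Box u=n-\operatorname{tr}_g\hat g+|T|^2,\qquad\partial_t(u-2\psi)=n-s.\tag{2.12}$$

**Lemma 2.3.** *Suppose $|u|\le\Lambda$ on $[t_0,t_1)$, where $t_1-t_0\le\Lambda$. Then on $[t_0+\sigma,t_1)$ the metric $g$ is uniformly equivalent to $\hat g$, and $F$ is bounded in every $C^k(\hat g)$. The bounds depend only on $\hat\omega,\Lambda,\sigma,k$ and $\beta(0)$.*

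*Proof.* Let $q=\operatorname{tr}_g\hat g$. Apply (2.6) to the forms $dz^j$ of $\hat g$-normal coordinates at a point. Since $L\,dz^j=0$, at that point
$$\Box q\le-\sum_j|\nabla dz^j|^2+Cq^2\le-|\partial q|^2/q+Cq^2.$$
Thus $\Box\log q\le Cq$. For large $K$, (2.12) gives
$$\Box\big((t-t_0)\log q+K(u-2\psi)\big)\le Kn.$$
This bounds $g$ below, and the bound on $u$ then bounds $g$ above.

We now use the regularity theorem of [S1, Theorem 1.7] and [JS, Theorem 1.2]. It states that along pluriclosed flow, uniform equivalence of $g$ to a fixed metric and a bound on $|b|$ imply estimates of all orders, interior in time. ∎

## 3. The Ricci potential as a one-form

A *potential* at time $t$ is a $(1,0)$-form $\zeta$ with
$$D\zeta=F+\mathrm i\partial\bar\partial(\log\det g-2\psi).$$
The right side is exact, so potentials exist. Since $b_1(M)=0$, they are unique up to adding $\mathrm i\partial h$ with $h$ real. Every potential satisfies
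$$\partial\zeta=b,\qquad\bar\nabla\zeta+(\bar\nabla\zeta)^*=g+Z,\qquad2\operatorname{Re}\delta\zeta=n-s,\qquad D(\zeta+\gamma)=\dot F.\tag{3.1}$$

**Lemma 3.1.** *Every potential at time $t_0$ extends to a family of potentials for $t\ge t_0$ satisfying*
$$\dot\zeta=L\zeta+\zeta+\partial\psi.\tag{3.2}$$
*For this family, put $Y=s+2\langle\zeta,\gamma\rangle$ and $\mathbf z=(\nabla\zeta,\ B\zeta-g)$. Then*
$$\Box|\zeta|^2=|\zeta|^2+Y-|\mathbf z|^2,\qquad\Box Y=-2\langle\mathbf a,\mathbf z\rangle-2R.\tag{3.3}$$

*Proof.* Take any smooth family of potentials $\zeta^0$ extending the given one. As $\partial\zeta^0=b$, we have
$$L\zeta^0+\zeta^0+\partial\psi=\partial\delta\zeta^0+\zeta^0+\gamma.$$
By (3.1) and (2.8), applying $D$ to this gives $\dot F-\mathrm i\partial\bar\partial s=D\dot\zeta^0$. Hence $\dot\zeta^0-L\zeta^0-\zeta^0-\partial\psi=\mathrm i\partial k$ for a smooth family of real functions $k$. Solve $\Box h=h-k$ with $h(t_0)=0$. Then $\zeta=\zeta^0+\mathrm i\partial h$ satisfies (3.2).

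By (3.1),
$$\langle B\zeta,g\rangle=\tfrac12(n-s)+\langle\zeta,\tau\rangle,\tag{3.4}$$
so $|\mathbf z|^2=E(\zeta)+s-2\langle\zeta,\tau\rangle$. Substituting this and $\partial\psi=\gamma+\tau$ in (2.6) gives the first identity of (3.3).

For the second, (2.8), (3.1) and (2.4) give
$$\Box s=2\langle G,\bar\nabla\zeta\rangle-2\delta\gamma.$$
Polarizing (2.6) gives
$$\Box\langle\zeta,\gamma\rangle=|\gamma|^2+\langle\tau,\gamma\rangle+\langle G,N\zeta\rangle-\langle\nabla\zeta,\nabla\gamma\rangle-\langle B\zeta,B\gamma\rangle.$$
Therefore
$$\Box Y=-2\langle\mathbf a,\mathbf z+\mathbf g\rangle-2\delta\gamma+2|\gamma|^2+2\langle\tau,\gamma\rangle.$$
The last formula of (2.4) finishes the proof. ∎

Let $P_{t,t'}$ be the solution operator of $\Box h=0$ from time $t$ to time $t'$.

**Proposition 3.2.** *Let $\zeta$ be as in Lemma 3.1, and put $w=\sqrt{1+|\zeta|^2}$.*

*(a) For $t'\ge t$, we have $w(t')\le Ce^{C(t'-t)}P_{t,t'}w(t)$.*

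*(b) If $w\le A$ on $M\times[t_0,t_0+\sigma]$, then $s\le C_\sigma A^2$ at time $t_0+\sigma$.*

*Proof.* (a) By (2.6), (2.7) and (3.2),
$$\Box w=\frac{\Box|\zeta|^2}{2w}+\frac{|\partial|\zeta|^2|^2}{4w^3}\le\tfrac12w+|\partial\psi|+\tfrac12|T||b|.$$
By (2.11) and $w\ge1$, it follows that $\Box(w+\Pi)\le C(w+\Pi)$. Since $w\le w+\Pi\le Cw$, the comparison principle gives (a).

(b) Let $\chi=(t-t_0)/(2\sigma)\in[0,\frac12]$ and
$$\Theta=|\zeta|^2+\chi Y-\chi^2R=|\zeta+\chi\gamma|^2+\chi(1-\chi)s.$$
By (2.9) and (3.3), the quadratic terms in $\Box\Theta$ form a square:
$$\Box\Theta=-|\mathbf z+\chi\mathbf a|^2+|\zeta|^2+(1+\chi')Y-\chi(2+2\chi'-\chi)R.$$
By (2.10), $-R\le C$ and $Y\le2s+CA^2$. By (3.4) and $|\tau|^2\le n|T|^2$,
$$|\mathbf z|^2\ge\frac1n\Big(\frac{n+s}2-\langle\zeta,\tau\rangle\Big)^2\ge\frac{(n+s)^2}{8n}-A^2|T|^2.$$
Consequently,
$$\Box\big(\Theta+|\zeta|^2+A^2|b|^2\big)\le C_\sigma A^2+2(2+\chi')s-\frac{(n+s)^2}{8n}\le C'_\sigma A^2.$$
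The function in parentheses is at most $CA^2$ at time $t_0$, and at least $s/4$ at time $t_0+\sigma$. The maximum principle gives (b). ∎

**Global existence.** Suppose the maximal existence time were finite. Proposition 3.2 bounds $w$, and then $s$, up to that time. So $u$ is bounded by (2.10) and (2.12), and Lemma 2.3 extends the flow. Hence the flow exists on $[0,\infty)$, as also follows from [S3].

## 4. Entropy and the heat equation

A *conjugate heat flow* on $[0,t_1]$ is a smooth family of probability measures $\nu_t=e^{-f}dV$ such that $\frac d{dt}\int h\,d\nu=\int\Box h\,d\nu$ for all smooth $h$. Its smooth positive terminal value can be prescribed arbitrarily. Put
$$\mathcal F=\int R_f\,d\nu,\qquad\mathcal N=\int f\,d\nu,\qquad\mathcal T=\int|T|^2d\nu,\qquad\mathcal W=\mathcal F+\mathcal N-n.$$
By (2.3),
$$\int_t^{t_1}\mathcal T\le\beta(t).\tag{4.1}$$

The next lemma is the version of Perelman's formulas for generalized Ricci flow (compare [ASU, §5] and [S2]).

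**Lemma 4.1.** *Along a conjugate heat flow,*
$$\mathcal F'=\int|\mathbf a_f|^2d\nu-\mathcal F,\qquad\mathcal N'=n-\mathcal F+\tfrac12\mathcal T,\qquad\mathcal W'=\int|\mathbf e_f|^2d\nu-\tfrac12\mathcal T.$$

*Proof.* For any real $h$, (2.5) gives
$$\mathcal F=\int\big(R_h+|\partial(f-h)|^2\big)d\nu.\tag{4.2}$$
Fix $t_0$, and let $h$ solve $\Box h=\frac12|T|^2$ with $h(t_0)=f(t_0)$. The gradient term in (4.2) vanishes to second order at $t_0$, so (2.9) gives the formula for $\mathcal F'$.

By (2.5), $\int\delta\gamma_f\,d\nu=\int|\gamma_f|^2d\nu$ and $\int\langle\tau,\gamma_f\rangle d\nu=-\frac12\mathcal T$. Conservation of mass gives $\int\dot f\,d\nu=\int(n+\operatorname{tr}G)\,d\nu$. Inserting these and (2.4) in $\mathcal N'=\int(\dot f-\Delta f)\,d\nu$ gives the second formula. They also give
$$\int\langle\mathbf a_f,\mathbf g\rangle d\nu=\mathcal F-\tfrac12\mathcal T,\tag{4.3}$$
from which the third formula follows. ∎

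**Lemma 4.2.** *Let $t_1\ge1$. For every conjugate heat flow on $[0,t_1]$ and every $t\le t_1-1$,*
$$\|f(0)\|_{C^2}\le C,\qquad\mathcal F(t)\le C,\qquad-C\le\mathcal N(t)\le0,$$
$$\int_0^{t_1-1}\!\!\int\big(|\mathbf e_f|^2+|T|^2\big)d\nu\,dt\le C.$$

*Proof.* The first bound holds because the kernel of $P_{0,1}$ is smooth and positive.

Let $\kappa=(1-e^{t-t_1})^{-1}$, so that $\kappa'=\kappa^2-\kappa$. From $|\mathbf a_f-\kappa\mathbf g|^2\ge0$, (4.3) and Lemma 4.1,
$$(\mathcal F-n\kappa)'\ge(2\kappa-1)(\mathcal F-n\kappa)-\kappa\mathcal T.$$
Multiply by the integrating factor $e^{-t}\kappa^{-2}$ and integrate up to $t_1$, where the boundary term vanishes. Since $\kappa$ is increasing, we obtain
$$\mathcal F(t)\le n\kappa(t)+\kappa(t)\int_t^{t_1}e^{t-r}\mathcal T(r)\,dr.$$
For $t\le t_1-1$, this and (4.1) give $\mathcal F(t)\le C$ and $\int_0^t(\mathcal F-n)\le C$. Hence $\mathcal N(t)\ge-C$.

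Jensen's inequality and $\int dV\le1$ give $\mathcal N\le0$. Thus $\mathcal W(t_1-1)\le C$, and integrating $\mathcal W'$ gives the last bound. ∎

The proof of the next lemma uses a gradient estimate in the style of Hamilton and Zhang [Z], and heat kernel concentration as in Hein–Naber [HN].

**Lemma 4.3.** *For all $t\ge0$ and all functions $0\le h\le1$,*
$$\sup_MP_{t,t+5}h\le C\big(\inf_MP_{t,t+5}h\big)^{3/4}.\tag{4.4}$$
*If $\nu$ is a conjugate heat flow defined up to time $t+5$, then for all $h\ge0$,*
$$\sup_MP_{t,t+5}h\le C\|h\|_{L^{3/2}(\nu_t)}.\tag{4.5}$$

*Proof.* For (4.4), we may assume by approximation that $h$ is smooth with $0<h<1$. Extend it by $\Box h=0$, and put $q=|\partial h|^2$ and $E=E(\partial h)$. Lemma 2.1 gives $\Box q\le-E$ and $|\partial q|^2\le2qE$. Hence
$$\Box(q/h)\le-h^{-1}\big(\sqrt E-\sqrt2\,q/h\big)^2\le0.$$
Since $\Box(h\log h)=-q/h$, the maximum principle gives $(t'-t)q/h+h\log h\le0$ at each time $t'\ge t$. So $\ell=\sqrt{-\log h(t+4)}$ satisfies $|\partial\ell|^2\le1/16$.

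Write $P=P_{t+4,t+5}$ and $k=P\ell$. The gradient bound persists along the heat flow of $\ell$. Applying the maximum principle to the square and the exponentials of this solution gives
$$P\ell^2\le k^2+\tfrac18,\qquad Pe^{-\lambda\ell}\le e^{-\lambda k+\lambda^2/16}\quad(\lambda\in\mathbb R).\tag{4.6}$$

We claim that $\operatorname{osc}k\le C$. Let $\nu_x=e^{-f_x}dV_{t+4}$ be the probability measure representing $P$ at $x$. By (4.6) and Chebyshev's inequality, the set $U_x=\{|\ell-k(x)|<1\}$ has $\nu_x(U_x)\ge1/2$. Lemma 4.2, applied to terminal data approximating the Dirac mass at $x$, gives $\int f_x\,d\nu_x\ge-C$. Write $|U|=\int_UdV_{t+4}$. By Jensen's inequality,
$$\lambda\,\nu_x(U_x)\le-\int f_x\,d\nu_x+\log\int e^{\lambda\mathbf 1_{U_x}}dV\le C+\log(1+e^\lambda|U_x|).$$
Taking $\lambda=-\log|U_x|$ gives $|U_x|\ge c$. The sets $U_x$ and $U_y$ are disjoint when $|k(x)-k(y)|\ge2$. Since $k(M)$ is an interval and $|M|\le1$, the claim follows.

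Now $h(t+5)=Pe^{-\ell^2}$. Use Jensen's inequality for a lower bound, and $-\ell^2\le\lambda^2/4-\lambda\ell$ with $\lambda=8k(x)/5$ for an upper bound at $x$. By (4.6),
$$e^{-k^2-1/8}\le h(t+5)\le e^{-4k^2/5}.$$
By the claim, $\frac45k(x)^2\ge\frac34k(y)^2-C$ for all $x,y$. This proves (4.4).

For (4.5), note that $\inf P_{t,t+5}\mathbf 1_U\le\nu_t(U)$. If $\|h\|_{L^{3/2}(\nu_t)}=1$, then (4.4) gives
$$P_{t,t+5}h=\int_0^\infty P_{t,t+5}\mathbf 1_{\{h>\lambda\}}\,d\lambda\le1+C\int_1^\infty\lambda^{-9/8}d\lambda\le C.\qquad∎$$

## 5. Uniform estimates

In this section $\|\cdot\|_p$ is the $L^p$ norm of the probability measure $\nu=e^{-f}dV$ at a given time.

**Lemma 5.1.** *If a real 1-form $\alpha$ is $L^2(\nu)$-orthogonal to all exact forms, then*
$$\|\alpha\|_1\le C\|d\alpha\|_2+C\|\mathbf e_f\|_2\|\alpha\|_2.$$

*Proof.* The Riemannian expression for $\rho_B^{1,1}$ is $-G=\mathrm{Ric}-\frac14H^2+\operatorname{Sym}\nabla^{LC}\theta$, where $H^2\ge0$ (see [GJS, §2.2]). Hence
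$$\mathrm{Ric}+\operatorname{Hess}f-\tfrac14H^2-g=\operatorname{Sym}\nabla^{LC}(\gamma_f+\bar\gamma_f)-G-g.$$
The Levi-Civita symbols are
$$\Gamma_{jk,\bar p}=\tfrac12(\partial_jg_{k\bar p}+\partial_kg_{j\bar p}),\qquad\Gamma_{jk,p}=0,\qquad\Gamma_{\bar kp,\bar j}=-\tfrac12\overline{T_{jk\bar p}}.$$
So the $(2,0)$-part of the right side is $\operatorname{Sym}\nabla\gamma_f$, and its $(1,1)$-part is the Hermitian part of $B\gamma_f-G-g$. Therefore
$$\mathrm{Ric}+\operatorname{Hess}f\ge(1-C|\mathbf e_f|)\,g.$$

Identify $\alpha$ with a vector field. Its weighted divergence vanishes, so for every vector field $\xi$ the weighted Bochner identity gives
$$\int\big(\nabla^{LC}_i\xi^j\,\nabla^{LC}_j\alpha^i+(\mathrm{Ric}+\operatorname{Hess}f)(\xi,\alpha)\big)d\nu=0.$$
Take $\xi=\Phi'(\alpha)$, where $\Phi(p)=\sqrt{r^2+|p|^2}$ and $r>0$. Then $0\le\Phi''\le1/r$. Split $\nabla^{LC}\alpha=A_++A_-$ into symmetric and skew parts. Since $A_+A_-+A_-A_+$ is skew, the first integrand equals
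$$\operatorname{tr}(\Phi''A_+^2)+\operatorname{tr}(\Phi''A_-^2)\ge-C|d\alpha|^2/r.$$
Also $\xi$ is a positive multiple of $\alpha$, with $|\alpha|-r\le g(\xi,\alpha)\le|\alpha|$. Thus
$$\|\alpha\|_1\le r+Cr^{-1}\|d\alpha\|_2^2+C\|\mathbf e_f\|_2\|\alpha\|_2.$$
Optimizing in $r$ proves the lemma. ∎

### Proof of Theorem B(1)

Let $A(t)$ be the infimum of $\sup_M\sqrt{1+|\zeta|^2}$ over all potentials at time $t$. By Proposition 3.2(a),
$$A(t')\le CA(t)\qquad(t\le t'\le t+7).\tag{5.1}$$
We show that $A$ is bounded.

Fix a conjugate heat flow on $[0,t_1]$, with $t_1$ arbitrarily large. For $t\le t_1-7$, put
$$\varepsilon_t^2=\int_{t+1}^{t+2}\big(\|\mathbf e_f\|_2^2+\|T\|_2^2\big).$$
Write $A=A(t)$. Choose a potential at time $t$ with $\sup w\le2A$, and evolve it by (3.2). By Proposition 3.2 and (2.10),
$$|\zeta|+|\gamma|\le CA\qquad\text{on }[t+1,t+2].$$
On this interval $-C\le\int R\,d\nu\le\mathcal F\le C$, by (2.10), (4.2) and Lemma 4.2. Integrating (2.9) and (2.11) against $\nu$ therefore gives
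$$\int_{t+1}^{t+2}\big(\|\mathbf a\|_2^2+\|\gamma\|_2^2\big)\le C.$$
So there is a time $r\in[t+1,t+2]$ at which
$$\|\mathbf e_f\|_2+\|T\|_2\le C\varepsilon_t,\qquad\|\mathbf a\|_2+\|\gamma\|_2\le C.$$

At time $r$, set $\alpha=2\operatorname{Im}(\zeta+\frac12\gamma)$. By (3.1) and (2.4), the $(1,1)$-part of $d\alpha$ is the Hermitian part of $g-(B\gamma-G)+N\gamma$. Its $(2,0)$-part is $-\mathrm i(b+\frac12\partial\gamma)$. With (2.1), this gives $|d\alpha|\le C(1+|\mathbf a|+|T||\gamma|)$. Hence
$$\|d\alpha\|_2\le C(1+\varepsilon_tA),\qquad\|\alpha\|_2\le CA.$$

Replacing $\zeta$ by $\zeta+\mathrm i\partial h$ replaces $\alpha$ by $\alpha+dh$. Choose $h$ to make the new form orthogonal to all exact forms. This leaves $d\alpha$ unchanged and does not increase $\|\alpha\|_2$. By Lemma 5.1, the new potential satisfies
$$\|w\|_1\le C(1+\varepsilon_tA),\qquad\|w\|_2\le CA.$$
Evolve it from time $r$ to $r+5$. Proposition 3.2(a), (4.5), (5.1) and Hölder's inequality give
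$$A(t+7)\le C\|w\|_{3/2}\le C\|w\|_1^{1/3}\|w\|_2^{2/3}\le C_1\big(A^{-1}+\varepsilon_t\big)^{1/3}A.$$

Let $\varepsilon_*=\frac12C_1^{-3}$. If $\varepsilon_t\le\varepsilon_*$ and $A(t)\ge1/\varepsilon_*$, then $A(t+7)\le A(t)$. Together with (5.1), this shows that $A(t+7)\le\max\{A(t),C\}$ whenever $\varepsilon_t\le\varepsilon_*$.

By Lemma 4.2, the number of $t\in7\mathbb N$ with $\varepsilon_t>\varepsilon_*$ is bounded independently of $t_1$. At each such step $A$ grows by at most a fixed factor, by (5.1). Thus $A(t)\le C$ for all $t$.

Proposition 3.2 and (2.10) now give $|s|+|\gamma|+|R|\le C$. The bound on the volume forms follows from (2.8). ∎

### Proof of Theorem B(2)

At any time, choose a potential with $|\zeta|\le C$, and put $\eta_k=b_{kj}\bar\zeta_j$. By (2.1) and $\partial\zeta=b$,
$$\delta\eta=\tfrac12|b|^2-(\tau,\zeta)-\tfrac12b_{kj}\overline{T_{kj\bar p}\zeta_p}.$$
Let $dm=e^{-\psi}dV$, which is uniformly equivalent to $dV$. Integrating, using (2.5) with $f=0$, we obtain
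$$\int|b|^2dm\le C\Big(\int|T|^2dm\Big)^{1/2}.\tag{5.2}$$
By (2.4) and (2.5), for any smooth $h$,
$$\frac d{dt}\int h\,dm=\int\big(\Box h+(n-R)h\big)dm.\tag{5.3}$$

Fix $t$ and write $\beta=\beta(t)$. On $[t,\infty)$ let $h=\beta-|b|^2$, so that $0\le h\le C$ and $\Box h\ge|T|^2$. Put $y=\int h\,dm$. By (5.2),
$$c\beta\le y+C\Big(\int|T|^2dm\Big)^{1/2}.$$
Since $y$ and $R$ are bounded, (5.3) gives $y'\ge c\beta^2-Cy$. Hence $y(t+1)\ge c\beta^2$.

By (5.3) again, $k=P_{t+1,t+6}h(t+1)$ satisfies $\int k\,dm\ge c\beta^2$, so $\sup k\ge c\beta^2$. By (4.4), $\inf k\ge c\beta^{8/3}$. As $h(t+6)\ge k$,
$$\beta(t+6)\le\beta(t)-c\,\beta(t)^{8/3}.$$
Iterating gives $\beta(t)\le C(1+t)^{-3/5}$. ∎

## 6. The sharp entropy bound

Fix $\hat\omega$ and $\Omega$. Write $\omega_\phi=\hat\omega+\mathrm i\partial\bar\partial\phi$ and $\mathcal L(\phi)=-\log\int e^{-\phi}\Omega$.

Let $\phi_t$, $0\le t\le t_1$, be a smooth path of Kähler potentials. Let $v_t$ be the weak geodesic with the same endpoints, which is $C^1$ by Chen [Ch]. We use three known results.

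* The function $t\mapsto\mathcal L(v_t)$ is convex (Berndtsson [B1]).
* The distribution of $\dot v_t$ with respect to $\omega_{v_t}^n$ is independent of $t$ (Berndtsson [B2]).
* One has $\int_0^{t_1}\!\int e^{-\dot v}\omega_v^n\,dt\le\int_0^{t_1}\!\int e^{-\dot\phi}\omega_\phi^n\,dt$. This is Lempert's principle of least action [Le, Theorem 1.1], for the invariant, convex, strongly continuous Lagrangian $\xi\mapsto\int e^{-\xi}\omega_\phi^n$.

Suppose $\phi_0=0$ and $\int e^{-\dot\phi}\omega_\phi^n\le e^\epsilon V_0$ for all $t$. The last two results give $\int e^{-\dot v_0}\hat\omega^n\le e^\epsilon V_0$. Jensen's inequality then gives $-\int\dot v_0\,\Omega\le\mathcal H(\hat\omega)+\epsilon$. By convexity,
$$\mathcal L(\phi_{t_1})\ge-t_1\big(\mathcal H(\hat\omega)+\epsilon\big).\tag{6.1}$$
Related uses of geodesics to bound $\mathcal H$ appear in [He], [DS] and [Hi].

### Proof of Theorem B(3)

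Take any conjugate heat flow $e^{-f}dV$ on $[0,t_1]$, with $t_1\ge1$. Solve the linear parabolic equation
$$\dot\varphi=\operatorname{tr}_\omega\omega_\varphi-n+f,\qquad\varphi_0=0.$$
The form $\omega_\varphi$ need not remain positive. We claim nevertheless that
$$\mathcal L(\varphi_{t_1})\ge-t_1\mathcal H(\hat\omega).\tag{6.2}$$

Consider the volume forms $\lambda_t=\exp(\operatorname{tr}_\omega\omega_\varphi-n)\,\omega^n$. By the equation for $\varphi$ and the inequality $x\le e^{x-1}$,
$$\int e^{-\dot\varphi}\lambda_t\le V_0,\qquad\omega_\varphi^n\le\lambda_t\ \text{ wherever }\omega_\varphi>0.\tag{6.3}$$
For small $t$, we have $\omega_\varphi>0$ everywhere. Interpolating there between $\omega_\varphi^n$ and $\lambda_t$ with a cutoff in time, we arrange that $\lambda_0=\hat\omega^n$ while keeping (6.3).

We use Berman's approximation of envelopes [Be]. For $K>0$, the Aubin–Yau theorem gives unique Kähler potentials $\phi_t$, smooth in $t$, with
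$$\omega_\phi^n=e^{K(\phi-\varphi)}\lambda_t.$$
In particular $\phi_0=0$. At a maximum of $\phi-\varphi$ we have $0<\omega_\phi\le\omega_\varphi$. So (6.3) gives $\phi\le\varphi$, and hence $\omega_\phi^n\le\lambda_t$.

Differentiating in $t$ gives
$$\dot\varphi-K^{-1}\partial_t\log\lambda=\dot\phi-K^{-1}\Delta_{\omega_\phi}\dot\phi.$$
Let $C'=\sup|\partial_t\log\lambda|$, which is independent of $K$. Then
$$e^{C'/K}e^{-\dot\varphi}\ge e^{-\dot\phi}\big(1+K^{-1}\Delta_{\omega_\phi}\dot\phi\big).$$
Integration by parts shows that $\int e^{-\dot\phi}\Delta_{\omega_\phi}\dot\phi\;\omega_\phi^n\ge0$. Therefore $\int e^{-\dot\phi}\omega_\phi^n\le e^{C'/K}V_0$. Apply (6.1), use $\mathcal L(\varphi)\ge\mathcal L(\phi)$, and let $K\to\infty$. This proves (6.2).

Since $\Omega=e^{f-u}\nu$, Jensen's inequality gives
$$\mathcal L(\varphi_{t_1})\le\int(\varphi+u-f)\,d\nu_{t_1}.$$
By (2.12), $\Box(\varphi+u)=f+|T|^2$. Lemma 4.1 therefore gives
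$$\frac d{dt}\int(\varphi+u-f)\,d\nu=\mathcal W+\tfrac12\mathcal T.$$
The initial value of this integral is bounded, by Lemma 4.2. With (6.2) and (4.1), we get
$$\int_0^{t_1}\mathcal W\,dt\ge-t_1\mathcal H(\hat\omega)-C_{\hat\omega}.$$
Finally, $\mathcal W(t)\le\mathcal W(t_1)+\frac12\beta(t)$ by Lemma 4.1 and (4.1). Theorem B(2) now yields
$$\mathcal W(t_1)\ge-\mathcal H(\hat\omega)-C_{\hat\omega}\,t_1^{-3/5}.$$
Since $\nu_{t_1}$ was arbitrary, this is the required bound on $\mu(F_{t_1})$. ∎

## 7. Local stability

Let $(\omega_*,X,f_*)$ be a soliton, with $\int e^{-f_*}dV=1$. Let $\mathcal X$ be the Hilbert space of exact real 2-forms of Sobolev class $W^{n+10,2}$.

**Proposition 7.1.** *There is $\epsilon>0$ such that the conclusion of Theorem A holds for every $F_0\in\mathcal S$ with $\|F_0-\omega_*\|_{\mathcal X}<2\epsilon$.*

*Proof.* The forms $\exp(-tX)^*F_t$ solve the modified flow
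$$\dot F=F-\rho_B-\mathrm{Lie}_XF,$$
which fixes $\omega_*$. By (2.2) and (2.3), this is a strictly parabolic quasilinear system for $(g,b)$. Its time-one map $\Psi$ is therefore $C^1$ near $\omega_*$ in $\omega_*+\mathcal X$, and $\Lambda=d\Psi_{\omega_*}$ is compact. Write $\mathcal X=\mathcal V\oplus\mathcal X_s$, where $\mathcal V$ is the finite-dimensional spectral subspace for eigenvalues of modulus at least 1. Choose an equivalent norm for which $\|\Lambda|_{\mathcal X_s}\|<1$.

*Step 1: identification of $\mathcal V$.* The linearized equation for $b$ is $\dot b=\Delta b+b-\mathrm{Lie}_Xb$. The Bochner formula and the soliton equation give
$$(\partial_t-\Delta+X)|b|^2=-|\nabla b|^2-|\bar\nabla b|^2.$$
Since $H^{2,0}(M)=0$,
$$\frac d{dt}\int|b|^2e^{-f_*}dV\le-c\int|b|^2e^{-f_*}dV.$$
So taking the $(2,0)$-part intertwines $\Lambda$ with a strict contraction, and this part must vanish on $\mathcal V$. By the $\partial\bar\partial$-lemma, every element of $\mathcal V$ has the form $\mathrm i\partial\bar\partial\phi$.

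On such forms the linearized flow is $\dot\phi=(\Delta-X+1)\phi$, modulo constants. This operator is self-adjoint on real functions in $L^2(e^{-f_*}dV)$. Futaki's weighted Poincaré inequality [Fu, §2.4] states that
$$\int|\partial\phi|^2e^{-f_*}dV\ge\int\phi^2e^{-f_*}dV$$
for $\phi$ of weighted mean zero, with equality exactly when $\operatorname{grad}\phi$ is holomorphic. Thus $\mathcal V=\mathrm i\partial\bar\partial\mathcal E$, where $\mathcal E$ is the space of real functions of weighted mean zero with holomorphic gradient.

*Step 2: fixed points.* For $\phi\in\mathcal E$, put $\xi=\frac12\operatorname{grad}\phi$. The field $J\xi$ is holomorphic and Killing, so it preserves $f_*$ and commutes with $X$. Hence $[\xi,X]=0$. It follows that $\exp(\xi)^*\omega_*$ is a fixed point of the modified flow. Since $\mathrm{Lie}_\xi\omega_*=\mathrm i\partial\bar\partial\phi$, these fixed points form, for small $\phi$, a submanifold $\mathcal Z$ with tangent space $\mathcal V$ at $\omega_*$.

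*Step 3: contraction.* Every point near $\omega_*$ is uniquely $z+y$, with $z\in\mathcal Z$ near $\omega_*$ and $y\in\mathcal X_s$ small. As the neighborhood shrinks,
$$\Psi(z+y)=z+\Lambda y+o(1)\|y\|.$$
Writing $\Psi(z+y)=z'+y'$, we obtain $\|y'\|\le q\|y\|$ and $\|z'-z\|\le C\|y\|$, with a fixed $q<1$. So the iterates of a sufficiently close point stay in the neighborhood and converge exponentially to some $\exp(\xi)^*\omega_*\in\mathcal Z$.

Lipschitz dependence on initial data gives the same at noninteger times. Lemma 2.3 and interpolation give exponential convergence in every $C^k$. Take $a=\exp(-\xi)$. ∎

## 8. Proof of Theorem A

Shrink $\epsilon$ so that the metrics of all forms within $2\epsilon$ of $\omega_*$ are uniformly equivalent to that of $\omega_*$. Define the upper semicontinuous function
$$\operatorname{dist}(F)=\inf_{a\in\mathrm{Aut}_0(M)}\|a^*F-\omega_*\|_{\mathcal X}.$$
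The flow commutes with automorphisms. So by Proposition 7.1, if $\operatorname{dist}(F_t)<2\epsilon$ at some time, then the conclusion of Theorem A holds and $\operatorname{dist}(F_t)\to0$.

For $p\in[0,1]$, let $F^p_t$ be the flow starting at $(1-p)\omega_*+pF_0\in\mathcal S$. Let
$$\mathcal I=\{p\in[0,1]:\operatorname{dist}(F^p_t)<2\epsilon\text{ for some }t\}.$$
This set contains $0$, and it is open by continuous dependence on initial data. It remains to show that it is closed.

Let $p_j\in\mathcal I$ converge to $p$. Let $t_j$ be the first nonnegative integer with $\operatorname{dist}(F^{p_j}_{t_j})<\epsilon$. Choose $a_j\in\mathrm{Aut}_0(M)$ with $\|a_j^*F^{p_j}_{t_j}-\omega_*\|_{\mathcal X}<\epsilon$.

**The sequence $t_j$ is bounded.** Suppose instead that $t_j\to\infty$ along a subsequence. Put $\tilde F^j_t=a_j^*F^{p_j}_{t_j+t}$. By Theorem B(1), the volume forms of these flows are uniformly equivalent to $\omega_*^n$ for $t\in[-3,2]$. By Lemma 2.3, a subsequence converges smoothly on $M\times[-2,1]$ to a flow $\tilde F_t$.

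Since $\operatorname{dist}(F^{p_j}_t)\to0$ as $t\to\infty$, and $\mathcal W(\omega_*,f_*)=-\mathcal H(\omega_*)$, there are a time $\bar t_j>t_j+1$ and a normalized function $f_j$ with
$$\mathcal W(F^{p_j}_{\bar t_j},f_j)\le-\mathcal H(\omega_*)+1/j.$$
Run the conjugate heat flow backwards from $f_j$. Theorem B(3), with $\hat\omega=\omega_*$, gives $\mathcal W(t_j-2)\ge-\mathcal H(\omega_*)-o(1)$. By Lemma 4.1, (4.1) and Theorem B(2),
$$\int_{t_j-2}^{\bar t_j}\!\int\big(|\mathbf e_f|^2+|T|^2\big)d\nu\,dt\le\mathcal W(\bar t_j)-\mathcal W(t_j-2)+\tfrac32\beta(t_j-2)\le o(1).$$

After pulling back by $a_j$ and shifting time, these conjugate heat flows have mass one and solve linear equations whose coefficients converge smoothly on $[-2,1]$. So a subsequence of their densities converges smoothly on $[-2,0]$ to a positive limit. In the limit, $T=0$ and $\mathbf e_f=0$.

Since $T=0$, the form $b$ is holomorphic and hence zero. Thus $\tilde F_{-1}$ is a Kähler–Ricci soliton on $(M,J)$. Solitons are unique modulo $\mathrm{Aut}_0(M)$ by Tian–Zhu [TZ1], so $\operatorname{dist}(\tilde F_{-1})=0$. Therefore $\operatorname{dist}(F^{p_j}_{t_j-1})<\epsilon$ for large $j$. This contradicts the minimality of $t_j$.

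**Conclusion.** Passing to a subsequence, we may assume that $t_j=t$ is constant. Then $F^{p_j}_t\to F^p_t$ smoothly, so the differentials of $a_j$ and $a_j^{-1}$ are uniformly bounded. By Montel's theorem, a subsequence of $a_j$ converges smoothly in $\mathrm{Aut}_0(M)$. Hence $\operatorname{dist}(F^p_t)\le\epsilon$, and $p\in\mathcal I$.

Thus $\mathcal I=[0,1]$, and the case $p=1$ is Theorem A. ∎
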